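\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{MainThm}{Main Theorem}
\newtheorem*{MainCor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}

\title[Asymptotic dimension of automorphism groups]
{Asymptotic dimension of automorphism groups of free products, hyperbolic groups, and right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

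\begin{document}

\begin{abstract}
Let $G$ be a free product of finitely many countable groups $G_i$ and a finitely generated free group. We prove that the group of outer automorphisms of $G$ that act on each $G_i$ by conjugation has finite asymptotic dimension, provided the groups $G_i$ and their inner automorphism groups do. Outside the smallest cases this hypothesis is also necessary.

It follows that $\Out(G)$ and $\Aut(G)$ have finite asymptotic dimension for every hyperbolic group, every toral relatively hyperbolic group, and every right-angled Artin group. The integral $K$-theoretic assembly map is therefore split injective for all of their subgroups with finite classifying spaces.
\end{abstract}

\maketitle

\section*{Introduction}

Finite asymptotic dimension (FAD) is the strongest condition in the hierarchy
\[
\mathrm{FAD}\Longrightarrow\mathrm{FDC}\Longrightarrow\mathrm{sFDC}\Longrightarrow\text{property A},
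\]
whose middle terms are finite decomposition complexity and its straight version. The first three conditions have consequences in algebraic $K$-theory. For example, Goldfarb \cite{Gol} proved that a group with sFDC and a finite classifying space is weakly regular coherent. He left open the position of automorphism groups such as $\Out(F_n)$ in the hierarchy.

Two later results are closest to ours. Bestvina--Bromberg--Fujiwara \cite{BBF} proved FAD for mapping class groups of surfaces. Bestvina--Guirardel--Horbez \cite{BGH} proved the weakest of the four conditions, property A, for $\Out(G)$ when $G$ is a torsion-free hyperbolic group, a toral relatively hyperbolic group, or a right-angled Artin group. They deduced this from a theorem about free products, and they expected the restriction on torsion to be unnecessary. We prove the strongest of the four conditions for all these groups and allow torsion in the hyperbolic case.

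Let $G=G_1*\dots*G_k*F_N$, where the $G_i$ are nontrivial countable groups, and let $\cF=\{G_1,\dots,G_k\}$. We write $\Out(G;\cF^{(t)})$ for the group of outer automorphisms whose representatives act on each $G_i$ as conjugation by some element of $G$. It is known as the Fouxe-Rabinovitch group.

\begin{MainThm}
Let $D\ge1$. If $\asdim G_i\le D$ and $\asdim G_i/Z(G_i)\le D$ for all $i$, then
\[
\asdim\Out(G;\cF^{(t)})\le C\,(D+1),
\]
where $C$ depends only on $k$ and $N$. Conversely, if $k+N\ge3$ and $\Out(G;\cF^{(t)})$ has FAD, then all the groups $G_i$ and $G_i/Z(G_i)$ have FAD.
\end{MainThm}

\begin{MainCor}
Let $G$ be a hyperbolic group, with or without torsion, a toral relatively hyperbolic group, or a right-angled Artin group. Then $\Out(G)$ and $\Aut(G)$ have FAD.
\end{MainCor}

The case $k=0$ is the group $\Out(F_N)$. It is a step in the induction, so it is proved along with the others. The applications depend on allowing arbitrary factors. In that setting the trees are not locally finite, and infinitely many automorphisms can have the same size.

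The proof maps the group to a compact space of $\R$-trees. A countable sum theorem lets us treat compact sets of trees of constant type one at a time. Near trees with a simplicial edge, the group breaks up into subsets of cosets of stabilizers of free factors. Near trees with dense orbits, all the automorphisms in a large ball produce long words that begin in boundedly many ways. Each such beginning contains repetitions, and these confine the automorphism to finitely many cosets of smaller subgroups.

The induction over free factors follows \cite{BGH}. The bound on directions is the index theorem of Gaboriau--Levitt \cite{GaL}, extended to free products by Horbez \cite{Hor}. Our sum theorem iterates the saturated union of Bell--Dranishnikov \cite{BD}; finite union theorems in the dynamical setting appear in \cite{Bon,Pil}. The markers in Section~\ref{S:dense} are modeled on Krieger's \cite{Kri}.

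\section{Geometric preliminaries}\label{S:prelim}

Countable groups carry proper left-invariant metrics. We use the following facts from \cite{BD,DS} without comment. Asymptotic dimension does not increase on passing to a subgroup. It is unchanged by passing to a subgroup of finite index or dividing by a finite normal subgroup. It is subadditive in extensions. A free product of groups of dimension at most $D$, where $D\ge1$, has dimension at most $D$.

Let $X$ be a metric space in which infinite distances are allowed.

\begin{Def}
An \emph{$(m,R)$-cover} of $W\subset X$ consists of $m$ families of subsets that together cover $W$. The diameters of all members are uniformly bounded, and distinct members of one family are more than $R$ apart.
\end{Def}

Thus $\asdim X<m$ if and only if $X$ has an $(m,R)$-cover for every $R$. The next lemma is standard.

\begin{Lem}\label{L:covers}
(1) If $W_1$ has an $(m,R)$-cover by sets of diameter at most $\Delta$, and $W_2$ has an $(m,\Delta+2R)$-cover, then $W_1\cup W_2$ has an $(m,R)$-cover.

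(2) If $W$ is covered by uniformly bounded sets, and each ball of radius $mR$ in $W$ meets at most $m$ of them, then $W$ has an $(m,R)$-cover.
\end{Lem}

\begin{proof}
(1) A member of the $i$-th family for $W_1$ lies within distance $R$ of at most one member of the $i$-th family for $W_2$. Merge it with that member if there is one.

(2) Let $\cA_j(x)$ be the collection of sets that meet the closed $jR$-ball about $x$. There is an index $j(x)<m$ with $\cA_{j(x)}(x)=\cA_{j(x)+1}(x)$. Call this collection $\cA(x)$. Partition $W$ according to $\cA(x)$, and sort the parts into families by the cardinality of $\cA(x)$. If $d(x,y)\le R$ and $j(x)\le j(y)$, then $\cA(x)\subset\cA(y)$. So if $x$ and $y$ belong to the same family, they belong to the same part.
\end{proof}

Repeated use of (1) has the following consequence. Fix finitely many subgroups of dimension less than $m$. Then every union of at most $n$ left cosets of these subgroups has an $(m,R)$-cover, with a bound on diameters that depends only on $n$ and $R$.

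Now let $\tau\colon X\to\cK$ be an arbitrary map to a compact metrizable space.

\begin{Def}
A compact set $Y\subset\cK$ is \emph{$m$-small} if, for every $R$, there is an open set $U\supset Y$ such that $\tau^{-1}(U)$ has an $(m,R)$-cover.
\end{Def}

\begin{Prop}[Sum theorem]\label{P:sum}
Let $Y_1,Y_2,\dots$ be $m$-small compact sets, and let $Y$ be compact.

(1) If $Y\subset\bigcup Y_j$, then $Y$ is $m$-small.

(2) If every compact subset of $Y\setminus\bigcup Y_j$ is $m'$-small, then $Y$ is $(m+m')$-small.
\end{Prop}

\begin{proof}
Fix $R$. We construct open sets $U_1\subset U_2\subset\cdots$ such that $Y_j\subset U_j$ and $\tau^{-1}(U_j)$ has an $(m,R)$-cover. Suppose the cover of $\tau^{-1}(U_j)$ has diameters at most $\Delta$. Choose a neighborhood of $Y_{j+1}$ whose preimage has an $(m,\Delta+2R)$-cover, and add it to $U_j$. Lemma~\ref{L:covers}(1) gives the next cover.

In case (1), compactness puts $Y$ inside one $U_j$. In case (2), the compact set $Y\setminus\bigcup U_j$ has an open neighborhood $V$ whose preimage has an $(m',R)$-cover. The compact set $Y\setminus V$ lies in one $U_j$, and we take $U=V\cup U_j$.
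\end{proof}

\begin{Cor}\label{C:strata}
Let $\kappa$ map a compact set $Y\subset\cK$ to a countable poset whose chains have at most $h$ elements. Suppose that $\{\kappa\ge t\}$ is an $F_\sigma$ set for every $t$. If every compact subset of $Y$ on which $\kappa$ is constant is $m$-small, then $Y$ is $hm$-small.
\end{Cor}

\begin{proof}
Suppose the chains with least element $t$ have at most $j$ elements. We show by induction on $j$ that each compact set $Y'\subset\{\kappa\ge t\}$ is $jm$-small. For $j=1$ this is the hypothesis. In general, the subset of $Y'$ where $\kappa>t$ is a countable union of compact $(j-1)m$-small sets, and $\kappa=t$ on the rest of $Y'$. So Proposition~\ref{P:sum}(2) applies. Finally, $Y$ is a countable union of such sets $Y'$, and Proposition~\ref{P:sum}(1) applies.
\end{proof}

\section{Trees over a free product}\label{S:trees}

Fix $G$ and $\cF$ as in the introduction, and put $r=k+N$ and $\Gamma=\Out(G;\cF^{(t)})$. An element or subgroup is \emph{peripheral} if it is conjugate into some $G_i$. The \emph{rank} $\rk V$ of a subgroup $V$ is the number of peripheral and infinite cyclic factors in its Kurosh decomposition. In this section and the next we exclude the \emph{sporadic} decompositions $G_1$, $\Z$, $G_1*G_2$, and $G_1*\Z$.

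A \emph{tree} is an $\R$-tree with an isometric action of $G$ in which each $G_i$ fixes a point. A \emph{free factor} is a vertex stabilizer in a simplicial tree with trivial edge stabilizers. It is \emph{proper} if it is neither peripheral, nor trivial, nor equal to $G$. A \emph{Grushko tree} is a minimal simplicial tree with trivial edge stabilizers and peripheral or trivial vertex stabilizers.

A tree is \emph{very small} if its tripod stabilizers are trivial and its arc stabilizers are trivial or maximal cyclic and nonperipheral. A point is \emph{special} if it is a branch point, or if it has two directions that are exchanged by an element of $G$. An \emph{edge} of a minimal tree is a maximal open arc without special points.

We need four results from Horbez \cite[Sections 3--5]{Hor}. For free groups, (T2) and (T3) come from \cite{GaL,Lev94}. See also \cite[Section 2]{BGH}.

\begin{itemize}
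\item[(T1)] The minimal subtree of a nontrivial limit of Grushko trees is very small.
\item[(T2)] Let a subgroup $V$ of finite rank act minimally and nontrivially on an $\R$-tree with trivial arc stabilizers, with its peripheral subgroups elliptic. Let $\nu(x)$ be the number of $V_x$-orbits of directions at $x$. Then
\[
\sum_{x\bmod V}\bigl(2\rk V_x+\nu(x)-2\bigr)\le2\rk V-2.
\]
All terms are nonnegative, and those at special points are positive.
\item[(T3)] A minimal very small tree has at most $2r-2$ orbits of branch points. If it has no edge, then it has dense orbits and trivial arc stabilizers.
\item[(T4)] In a minimal very small simplicial tree with one orbit of edges, a nontrivial edge stabilizer is contained in a proper free factor.
\end{itemize}

When arc stabilizers are trivial, a nontrivial elliptic element has exactly one fixed point. Consequently, a subgroup without a fixed point contains a hyperbolic element, and its minimal subtree contains every point at which it has a nontrivial stabilizer.

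\begin{Lem}\label{L:chain}
Let $T_1,\dots,T_j$ be trees with trivial arc stabilizers. Suppose that for each $i$ there is an element $q_i$ that is hyperbolic in $T_i$ and elliptic in $T_{i+1},\dots,T_j$. Then $j\le2r-1$.
\end{Lem}

\begin{proof}
Give a finite list $\cV$ of nontrivial subgroups the weight $\sum_{V\in\cV}(2\rk V-1)$. Start with $\cV_{j+1}=\{G\}$, of weight $2r-1$. To obtain $\cV_i$ from $\cV_{i+1}$, keep each $V$ that fixes a point of $T_i$. Replace every other $V$ by representatives of the $V$-conjugacy classes of its nontrivial point stabilizers in $T_i$. By (T2), each replacement lowers the weight by at least one.

An element that is elliptic in $T_{i+1},\dots,T_j$ is conjugate into a member of $\cV_{i+1}$. So $q_i$ forces a replacement at step $i$. Since the weight stays nonnegative, $j\le 2r-1$.
\end{proof}

\subsection{A compact space of trees}

Fix a Grushko tree $T_0$ with edges of length one and a base vertex $p_0$. If $k\ge1$, let $p_0$ be the vertex fixed by $G_1$. If $k=0$, let $T_0$ be the Cayley tree of a basis and let $p_0=1$. Let $B$ consist of a basis of $F_N$ and one nontrivial element from each of $G_2,\dots,G_k$. Write $\iota_z$ for conjugation by $z$.

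We represent each element of $\Gamma$ by one automorphism $\varphi$, and we identify the element with this representative. If $k\ge1$, choose $\varphi$ to be the identity on $G_1$. If $k=0$, we use Mosher's section \cite{Mos}. Fix three ends $\xi_1,\xi_2,\xi_3$ of $T_0$ with median $1$. For $\psi\in\Aut(G)$, let $\mu(\psi)\in G$ be the median of the ends $\psi^{-1}\xi_i$. Since $\mu(\psi\iota_h)=h^{-1}\mu(\psi)$, each outer class contains a unique $\varphi$ with $\mu(\varphi)=1$.

Define
\[
L_\varphi(g)=d(p_0,\varphi(g)p_0),\qquad a(\varphi)=\max_{b\in B}L_\varphi(b)\ge1.
\]
The function $L_\varphi$ is constant on each $G_i\setminus\{1\}$ and vanishes on $G_1$. Hence $L_\varphi(g)\le|g|\,a(\varphi)$, where $|g|$ is the word length with respect to $B\cup\bigcup G_i$.

The \emph{level} $\lambda=\lambda(\varphi)$ is the largest power of $2$ not exceeding $a(\varphi)$. Put
\[
\tau(\varphi)=L_\varphi/\lambda(\varphi)\in\R^G,
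\]
and let $\cK$ be the closure of $\tau(\Gamma)$. This is a compact metrizable space. Each $L\in\cK$ has the form $L(g)=d(p,gp)$ for a based tree $(T,p)$ spanned by the orbit of $p$. Convergence in $\cK$ is convergence of the finite subtrees spanned by finite parts of this orbit.

\begin{Lem}\label{L:base}
(1) For each $R$ there is a finite set $S_R\subset\Aut(G)$ with the following property. If $d(\varphi,\varphi')\le R$ in $\Gamma$, then $\varphi'=\iota_z\varphi s$ for some $s\in S_R$ and some $z$ fixing $p_0$. In particular, $L_{\varphi'}=L_\varphi\circ s$.

(2) Every $(T,p)\in\cK$ contains a hyperbolic element. If its minimal subtree $T_{\min}$ has no edge, then $p$ lies in the closure of $T_{\min}$.
\end{Lem}

\begin{proof}
Suppose $k\ge1$. An automorphism that is the identity on $G_1$ is determined by its outer class up to $\iota_z$ with $z\in Z(G_1)$. Such $\iota_z$ commute with all these automorphisms, which gives (1).

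For $1\ne g\in G_1$, the identity $L(h^{-1}gh)=2L(h)$ holds on $\tau(\Gamma)$, and hence on $\cK$. So $p$ is the only fixed point of $g$ in $T$. Some $b\in B$ moves $p$, and then $g\,bgb^{-1}$ is hyperbolic. As $g$ fixes a point of $T_{\min}$, we have $p\in T_{\min}$.

Suppose $k=0$. For $z\in T_0$ and $\psi\in\Aut(G)$, the map $h\mapsto\psi(h)z$ has backtracking at most $\sum_b d(z,\psi(b)z)$, by the bounded cancellation lemma \cite[Lemma 3.1]{BFH}. It therefore sends the median of three ends to within that distance of the median of their images. Thus
\begin{equation}\label{E:bbt}
d\bigl(p_0,\psi(\mu(\psi))z\bigr)\le\sum_{b\in B}d(z,\psi(b)z).
\end{equation}
Fix $s\in\Aut(G)$. Bounded cancellation for $s^{-1}$ shows that $\mu(\varphi s)$ stays in a finite set as $\varphi$ ranges over $\Gamma$. The representative of the class of $\varphi s$ is $\varphi s\iota_{\mu(\varphi s)}$, which gives (1).

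Now apply \eqref{E:bbt} to $\psi=\varphi s$ and pass to the limit along a subsequence. For each $(T,p)\in\cK$ and each $s$, we obtain $h\in G$ with
\[
d(p,hx)\le\sum_{b\in B}d(x,s(b)x)\quad\text{for all }x\in T,
\]
and $h=1$ when $s$ is the identity. A global fixed point would therefore equal $p$, which is moved by some $b\in B$. So $T$ has no global fixed point, and it contains a hyperbolic element because $G$ is finitely generated. If $T_{\min}$ has no edge, it has dense orbits. By Levitt--Lustig \cite[Section 2]{LL}, we can then choose $s$ and $x\in T_{\min}$ to make the right side arbitrarily small.
\end{proof}

Let $E$ be a finite set of conjugacy classes of $G$, and let $\Gamma_E\le\Gamma$ be the subgroup that fixes each of them. Let $\cK_E$ be the closure of $\tau(\Gamma_E)$. Let $X$ be the group $\Gamma_E$ with its metric modified so that \emph{points of different levels are at infinite distance}. From now on, smallness refers to the map $\tau\colon X\to\cK_E$.

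\subsection{Trees with edges}

Let $(T,p)\in\cK$, and let $e$ be an edge of $T_{\min}$. Collapsing the complement of the orbit of $e$ gives a very small simplicial tree $\sigma$ with one orbit of edges. Let $\cE(T)$ be the set of splittings $\sigma$ obtained in this way. Only countably many splittings occur, since their vertex groups are generated by finitely many elements and finitely many conjugates of the $G_i$.

\begin{Lem}\label{L:edges}
The set $\cE(T)$ has fewer than $3r$ elements. For each $\sigma$, the set of $T\in\cK$ with $\sigma\in\cE(T)$ is an $F_\sigma$ set.
\end{Lem}

\begin{proof}
Collapse the complement of finitely many orbits of edges. The result is a minimal very small simplicial tree, and we take its special points as vertices. There are at most $2r-2$ orbits of branch points. Every other special point is the fixed point of a conjugate of some $G_i$. The quotient graph has first Betti number at most $N$. So it has at most $(2r-2+k)-1+N<3r$ edges.

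For the second statement, we show that having an edge of length at least $\varepsilon$ dual to $\sigma$ is a closed condition. Give the edges of $\sigma$ length $\varepsilon$. The condition says that there is an equivariant $1$-Lipschitz map $T_{\min}\to\sigma$ that sends the preimage of each open edge isometrically onto that edge.

Take an ultralimit of such maps. The target is a simplicial tree whose minimal subtree is $\sigma$. The preimage of each open edge is either empty or mapped isometrically onto it. In particular the limit map sends segments monotonically to segments. It therefore carries the minimal subtree of the source onto $\sigma$, and this restriction is the required map.
\end{proof}

\begin{Prop}\label{P:edges}
Suppose the stabilizer in $\Gamma$ of the conjugacy class of every proper free factor has dimension less than $m$. Then a compact set $Y\subset\cK_E$ on which $\cE$ is constant and nonempty is $m$-small.
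\end{Prop}

\begin{proof}
Let $\Lambda\le\Gamma$ be the stabilizer of the finite set $\cE$, and choose $\sigma\in\cE$. If $\sigma$ has trivial edge groups, then one of its vertex groups is a proper free factor, because $G$ is not sporadic. Otherwise, by (T4), the smallest free factor containing an edge group is proper. In both cases a subgroup of finite index in $\Lambda$ preserves the conjugacy class of a proper free factor. So $\asdim\Lambda<m$.

Fix $R$. If the outer class of $s\in S_R$ is not in $\Lambda$, then the compact sets $Y$ and $Y\circ s$ are disjoint. Choose an open set $U\supset Y$ that is disjoint from $U\circ s$ for all of these finitely many $s$. By Lemma~\ref{L:base}(1), two points of $\tau^{-1}(U)$ at distance at most $R$ in $X$ lie in one left coset of $\Lambda$. Hence $\tau^{-1}(U)$ is a union of sets that are more than $R$ apart, each contained in a coset of $\Lambda$. Cover each of them by translating a fixed $(m,R)$-cover of $\Lambda$.
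\end{proof}

\section{Trees with dense orbits}\label{S:dense}

Let $\cD(E)$ be the set of minimal trees with trivial arc stabilizers in which all classes in $E$ are elliptic. For $q\in G$, we write $E\cup q$ for $E$ together with the conjugacy class of $q$. Call $q$ \emph{new} if $\cD(E\cup q)\ne\cD(E)$.

In this section, $Y\subset\cK_E$ is a compact set with two properties:
\begin{itemize}
\item $\cE(T)=\emptyset$ for every $(T,p)\in Y$;
\item the stabilizer of $p$ is one and the same subgroup $H$ for all $(T,p)\in Y$.
\end{itemize}
A statement holds \emph{near $Y$} if it holds for every $\varphi\in X$ with $\tau(\varphi)$ in some neighborhood of $Y$. We will prove the following.

\begin{Prop}\label{P:dense}
If $\asdim\Gamma_{E\cup q}<m$ for every new element $q$, then $Y$ is $4rm$-small.
\end{Prop}

Let $(T,p)\in Y$, and let $I$ be a nondegenerate oriented arc in $T$. By Lemma~\ref{L:base}(2), the interior of $I$ lies in $T_{\min}$, so special points are dense in $I$. By (T2), there are finitely many orbits of directions at special points. So two special points inside $I$ have their forward directions in the same orbit. This proves:

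\begin{itemize}
\item[$(*)$] Some hyperbolic element translates a nondegenerate subarc of $I$ forward within $I$.
\end{itemize}

In particular, $T$ has arbitrarily small positive translation lengths. The positive translation lengths of $\tau(\varphi)$ are at least $1/\lambda(\varphi)$. Hence $\lambda(\varphi)$ is as large as we wish near $Y$. Since $\Gamma_E$ preserves the translation lengths in $T_0$ of the classes in $E$, these classes are elliptic in every tree of $Y$. Consequently, \emph{an element that is hyperbolic in some tree of $Y$ is new}.

For each $\varphi$, choose $b\in B$ with $L_\varphi(b)=a(\varphi)$. The oriented segment $[p_0,\varphi(b)p_0]$ of $T_0$ is the \emph{leg} of $\varphi$. Its length is at least $\lambda$. The \emph{position} of a point on the leg is its distance from $p_0$.

\begin{Lem}\label{L:recur}
For every $\theta>0$ there are $\delta>0$ and a finite set $Q$ of new elements such that the following holds near $Y$. Every subsegment $I$ of the leg of length at least $\theta\lambda$ contains an edge path $I'$ of length at least $\delta\lambda$ that is translated forward within $I$, by at least $\delta\lambda$, by $\varphi(q)$ for some $q\in Q$.
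\end{Lem}

\begin{proof}
Exhaust the new elements by finite sets $Q_j$. If the statement fails, there are $\varphi_j$ with $\tau(\varphi_j)$ approaching $Y$, and segments $I_j$ for which it fails with $Q_j$ and $\delta=1/j$. After passing to a subsequence, $\tau(\varphi_j)$ converges to some $(T,p)\in Y$, the generator $b$ is constant, and the $I_j$ converge to a nondegenerate arc $I\subset[p,bp]$.

Apply $(*)$ to $I$ to obtain an element $q$. It is new, and its axis meets $I$, with the same orientation, in an arc longer than its translation length. The translation length of $\varphi_j(q)$ and the position of its axis along the leg converge after rescaling. So $q$ works for all large $j$ with a fixed $\delta>0$, a contradiction.
\end{proof}

A segment $I$ of $T_0$ has \emph{period} $t$, where $0<t<|I|$, if some element of $G$ moves the initial subsegment of length $|I|-t$ forward by $t$ along $I$.

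\begin{Lem}\label{L:period}
For every $\theta>0$ there is $\pi>0$ such that, near $Y$, no subsegment of the leg of length at least $\theta\lambda$ has a period less than $\pi\lambda$.
\end{Lem}

\begin{proof}
Take $\delta$ and $Q$ from Lemma~\ref{L:recur}. Let $M\ge 3$ bound the translation lengths in $T_0$ of the elements of $Q$, and put $\pi=\delta/M$.

Suppose $c\in G$ realizes a period $t<\pi\lambda$ of such a segment $I$. Let $I'$ and $q$ be as in Lemma~\ref{L:recur}. Choose an edge $e$ of $I'$ such that $ce$ also lies in $I'$. Then $c\varphi(q)e=\varphi(q)ce$. Edge stabilizers in $T_0$ are trivial, so $c$ and $\varphi(q)$ commute. They therefore have a common axis and generate a cyclic group $\langle c_0\rangle$.

Write $\varphi(q)=c_0^{\,j}$. Comparing translation lengths gives $|j|\ge\delta\lambda/t>M$. But $q$ is the $j$-th power of the nonperipheral element $\varphi^{-1}(c_0)$, so its translation length in $T_0$ is at least $|j|$. This is a contradiction.
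\end{proof}

The next lemma is where we use that $H$ is constant on $Y$. The number of classes in it does not depend on $R$.

\begin{Lem}\label{L:directions}
For every $R$ there is $\rho\in(0,1/5]$ such that, for every $\eta\in(0,\rho)$, the following holds for $\varphi$ near $Y$. The $R$-ball about $\varphi$ in $X$ can be divided into at most $2r$ classes with this property. If $\varphi'$ and $\varphi''$ are in one class, then some element of $G$ carries the part of the leg of $\varphi'$ between positions $\eta\lambda$ and $4\rho\lambda$ into the leg of $\varphi''$. It preserves orientation and shifts positions by at most $\eta\lambda$.
\end{Lem}

\begin{proof}
Consider the finite set $\Omega=\{s(b):s\in S_R,\ b\in B\}$. For $(T,p)\in Y$, let $\Omega_T$ consist of those $w\in\Omega$ with $d(p,wp)>1/2$.

There are at most $2r$ orbits of directions at $p$ under $H$. If $p\in T_{\min}$, this follows from (T2). Otherwise there is only one direction, by Lemma~\ref{L:base}(2). So we can choose elements $h_w\in H$ such that the segments $[p,h_wwp]$, for $w\in\Omega_T$, leave $p$ in at most $2r$ directions. This divides $\Omega_T$ into at most $2r$ classes. For some $\rho_T>0$, the segments in each class share an initial segment longer than $5\rho_T$.

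These finitely many strict inequalities persist on a neighborhood of $(T,p)$. So do the inequalities $d(p,wp)<1$ for $w\in\Omega\setminus\Omega_T$. Cover $Y$ by finitely many such neighborhoods, and let $\rho$ be the minimum of $1/5$ and the corresponding $\rho_T$. Only finitely many elements $h_w$ have been used, and each of them fixes the base point of \emph{every} tree in $Y$. So, given $\eta$, they all satisfy $L_\varphi(h_w)<\eta\lambda/2$ near $Y$.

Let $\tau(\varphi)$ lie in the chosen neighborhood of $(T,p)$, and let $\varphi'$ lie in the $R$-ball about $\varphi$ in $X$. Then $\varphi'$ has the same level $\lambda$. By Lemma~\ref{L:base}(1), its leg is a translate of $[p_0,\varphi(w)p_0]$ for some $w\in\Omega$. The leg has length at least $\lambda$, so $w\in\Omega_T$. Assign to $\varphi'$ the class of $w$.

The element $\varphi(h_w)$ moves the initial point of $[p_0,\varphi(w)p_0]$ by less than $\eta\lambda/2$. So the translated segment and $[p_0,\varphi(h_ww)p_0]$ coincide apart from initial pieces shorter than $\eta\lambda/2$. Positions on the two segments differ by less than $\eta\lambda/2$. For $w$ in one class, the segments $[p_0,\varphi(h_ww)p_0]$ agree up to position $5\rho\lambda$. Composing the identifications for $\varphi'$ and $\varphi''$ proves the lemma.
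\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:dense}]
Fix $R_0$ and put $R=4rmR_0$. Choose constants in the following order:
\begin{itemize}
\item $\rho$ from Lemma~\ref{L:directions}, applied to $R$;
\item $\delta\le\rho$ and $Q$ from Lemma~\ref{L:recur}, with $\theta=\rho$;
\item $\pi\le\delta/4$ from Lemma~\ref{L:period}, with $\theta=\delta/4$;
\item $\eta=\pi/10$.
\end{itemize}
Choose an open set $U\supset Y$ such that the three lemmas hold on $W=\tau^{-1}(U)$, and such that $\pi\lambda\ge100$ on $W$. We will find an $(4rm,R_0)$-cover of $W$.

\smallskip
\emph{Step 1: markers.}
A \emph{word} is a $G$-orbit of oriented edge paths in $T_0$. Fix a total order on the set of words. At level $\lambda$, put
\[
\ell=\lceil\delta\lambda/4\rceil,\qquad u=\lfloor\pi\lambda/2\rfloor,\qquad n=\lceil\rho\lambda\rceil.
\]
For $\varphi\in W$, the \emph{block} at an integer position $i$ is the word of length $\ell$ that begins at position $i$ of the leg. By Lemma~\ref{L:period}, blocks at distinct positions less than $\pi\lambda$ apart are distinct.

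Call $i$ a \emph{marker} if the blocks at positions $i-u,\dots,i+u$ all exist and the block at $i$ is the least of them. Distinct markers are more than $u$ apart.

Every subsegment $I$ of the leg of length $n$ contains a marker. Indeed, let $I'\subset I$ be given by Lemma~\ref{L:recur}. Suppose it begins at $i_0$ and is translated by $t$. Since $2u+\ell\le\delta\lambda$, the blocks at $i$ and $i+t$ agree for $i_0\le i\le i_0+2u$. So the sequence of blocks at positions $i_0,\dots,i_0+t+2u$ is periodic with period $t$. Its minimum is attained at one of the $t$ positions $i_0+u,\dots,i_0+u+t-1$, and that position is a marker.

Let $i(\varphi)$ be the first marker at or after position $n$. Then $i(\varphi)\le2n$. Let $v(\varphi)$ be the word of length $n$ that begins at $i(\varphi)$. Both are determined by the part of the leg between positions $\eta\lambda$ and $4\rho\lambda$.

\smallskip
\emph{Step 2: the function $v$ takes at most $4r$ values on each $R$-ball of $W$.}
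Consider the elements of $W$ in one class from Lemma~\ref{L:directions}, and fix one of them, $\varphi''$. For any other one, $\varphi'$, the relevant part of its leg is identified with part of the leg of $\varphi''$, with a shift $j$ satisfying $|j|\le\eta\lambda$. So $v(\varphi')$ is the word of length $n$ that begins at the first marker of $\varphi''$ at or after $n+j$.

Since $2\eta\lambda\le u$, the interval $[n-\eta\lambda,n+\eta\lambda]$ contains at most one marker of $\varphi''$. Hence there are at most two possibilities for $v(\varphi')$. There are at most $2r$ classes.

\smallskip
\emph{Step 3: the fibers of $v$.}
Let $P$ be a nonempty set consisting of all $\varphi\in W$ with a given level $\lambda$ and a given word $v(\varphi)=v$. Fix a path $J\subset T_0$ representing $v$.

Let $\varphi\in P$, and apply Lemma~\ref{L:recur} to the occurrence of $v$ in its leg. For some $q\in Q$, a conjugate of $\varphi(q)$ translates a subpath of $J$ forward within $J$. This subpath has length at least $\delta\lambda\ge2\ell$. So it contains a block whose position in $J$ is a multiple of $\ell$.

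There are at most $n/\ell$ such positions. Each block occurs at most $n/(\pi\lambda)+1$ times in $J$. An element of $G$ is determined by the image of one edge of $T_0$. Hence the conjugacy class of $\varphi(q)$ belongs to a set that depends only on $P$ and has at most
\[
M'=\frac{8\rho}{\delta}\Bigl(\frac{2\rho}{\pi}+1\Bigr)
\]
elements. This bound does not depend on $\lambda$ or $v$.

The elements of $\Gamma_E$ that send the class of $q$ to a given class form a left coset of $\Gamma_{E\cup q}$, if there are any. So $P$ is covered by at most $M'|Q|$ left cosets of the subgroups $\Gamma_{E\cup q}$ with $q\in Q$. These subgroups have dimension less than $m$. By the remark after Lemma~\ref{L:covers}, all the sets $P$ have $(m,2R)$-covers by subsets of $P$, with a common bound on diameters.

Together these covers form a uniformly bounded cover of $W$. An $R$-ball of $W$ meets at most $4r$ of the sets $P$, and at most $m$ members of the cover of each. Lemma~\ref{L:covers}(2) gives an $(4rm,R_0)$-cover of $W$.
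\end{proof}

We can now combine the two kinds of trees.

\begin{Thm}\label{T:step}
Suppose $G$ is not sporadic, and the stabilizer in $\Gamma$ of the conjugacy class of every proper free factor has dimension less than $m_0$. Then
\[
\asdim\Gamma<(24r^3)^{2r}m_0.
\]
\end{Thm}

\begin{proof}
Fix $E$. Suppose that $m\ge m_0$ and that $\asdim\Gamma_{E\cup q}<m$ for every new $q$. We first prove
\begin{equation}\label{E:step}
\asdim\Gamma_E<24r^3m.
\end{equation}

Let $Y_0\subset\cK_E$ be a compact set on which $\cE=\emptyset$. Consider the stabilizers of the base points of the trees in $Y_0$. By (T2) they have rank less than $r$. Each is generated by finitely many elements and finitely many conjugates of the $G_i$, so there are countably many of them.

If $H\subsetneq H'$ are two of these stabilizers, then $\rk H<\rk H'$. This is clear when $H$ is trivial. Otherwise, $H'$ has no fixed point in the tree that defines $H$, and (T2) applies to this action of $H'$. So chains of these stabilizers have at most $r$ elements. The condition that a given subgroup fixes the base point is closed. By Corollary~\ref{C:strata} and Proposition~\ref{P:dense}, the set $Y_0$ is $4r^2m$-small.

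Next apply Corollary~\ref{C:strata} to $\cK_E$ and the function $\cE$, using Lemma~\ref{L:edges} and Proposition~\ref{P:edges}. It shows that $\cK_E$ is $12r^3m$-small. Thus $X$ has a $(12r^3m,R)$-cover for every $R$.

It remains to restore the original metric on $\Gamma_E$. Fix $R$. By Lemma~\ref{L:base}(1), there is an integer $n_R\ge1$ such that $\log_2\lambda$ changes by at most $n_R$ between points at distance at most $R$. Group the levels into slabs of $n_R$ consecutive levels. By Lemma~\ref{L:covers}(1), the slabs have $(12r^3m,R)$-covers with a common bound on diameters. Distinct slabs of the same parity are more than $R$ apart. Using separate families for the two parities proves \eqref{E:step}.

Define the \emph{depth} of $E$ to be the largest $j$ for which there is a chain
\[
\cD(E)\supsetneq\cD(E\cup q_1)\supsetneq\dots\supsetneq\cD(E\cup q_1\cup\dots\cup q_j).
\]
Choose a tree $T_i$ in the $i$-th successive difference. Then $q_i$ is hyperbolic in $T_i$ and elliptic in the later trees, so the depth is at most $2r-1$ by Lemma~\ref{L:chain}. Adding a new element lowers the depth, and at depth zero there are no new elements. By induction, \eqref{E:step} gives $\asdim\Gamma_E<(24r^3)^{j+1}m_0$ when $E$ has depth $j$. Take $E=\emptyset$.
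\end{proof}

\section{Applications}

\subsection{Automorphisms of free products}

\begin{proof}[Proof of the Main Theorem]
We use induction on $\xi(G,\cF)=k+2N$, with $D$ fixed. In the sporadic cases the group $\Gamma$ is known explicitly; see \cite[Section 1]{BGH}. It is finite for $G_1$ and for $\Z$. For $G_1*G_2$ it is $G_1/Z(G_1)\times G_2/Z(G_2)$. For $G_1*\Z$ it contains $(G_1\times G_1)/Z(G_1)$ with index two, and this subgroup is an extension of $G_1/Z(G_1)$ with kernel $G_1$. In each case $\asdim\Gamma\le2D$.

Suppose $G$ is not sporadic, and let $A$ be a proper free factor. Write $\cF_A$ for its induced system of peripheral factors. Let $\cF'$ consist of $A$ and suitable conjugates of those $G_i$ that are not conjugate into $A$. Since $A$ is malnormal, restriction defines a homomorphism from the stabilizer of its conjugacy class to $\Out(A;\cF_A^{(t)})$. The kernel lies in $\Out(G;\cF'^{(t)})$.

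We have $2\le\xi(A,\cF_A)<\xi(G,\cF)$, and
\[
\xi(G,\cF')=\xi(G,\cF)-\xi(A,\cF_A)+1<\xi(G,\cF).
\]
The factor $A$ satisfies the hypotheses with the same $D$, because $\asdim A\le D$ and $A$ is either infinite cyclic or centerless. By induction, the stabilizer of $A$ has dimension less than $C'(D+1)$, where $C'$ depends only on $\xi(G,\cF)$. Theorem~\ref{T:step} completes the induction.

For the converse, write $G=G_i*B_1*B_2$ compatibly with $\cF$, with $B_1$ and $B_2$ nontrivial. Conjugating only $B_1$ by elements of $G_i$ embeds $G_i$ in $\Gamma$. Conjugating only $G_i$ by its own elements embeds $G_i/Z(G_i)$.
\end{proof}

\begin{Cor}\label{C:grushko}
Let $G=G_1*\dots*G_k*F_N$ be the Grushko decomposition of a finitely generated group. If all the groups $G_i$, $G_i/Z(G_i)$, and $\Out(G_i)$ have FAD, then so does $\Out(G)$.
\end{Cor}

\begin{proof}
A subgroup of finite index in $\Out(G)$ preserves the conjugacy class of each $G_i$. It maps to $\prod\Out(G_i)$ with kernel $\Out(G;\cF^{(t)})$.
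\end{proof}

\subsection{Right-angled Artin groups and hyperbolic groups}

We now prove the Corollary stated in the introduction. We use FAD for mapping class groups \cite{BBF}, for $GL_n(\Z)$ \cite{Ji}, for right-angled Artin groups \cite{Wri}, and for hyperbolic and toral relatively hyperbolic groups \cite{Osi}. For all the groups $G$ in question, $G/Z(G)$ has FAD. So it suffices to treat $\Out(G)$.

\begin{Thm}
If $G$ is a right-angled Artin group or a toral relatively hyperbolic group, then $\Out(G)$ has FAD.
\end{Thm}

\begin{proof}
Let $G$ be a right-angled Artin group. By Day--Wade \cite{DW}, a subgroup of finite index in $\Out(G)$ has a finite subnormal series with quotients of three kinds. These are finitely generated free abelian groups, groups $GL_n(\Z)$, and Fouxe-Rabinovitch groups of free products whose factors are right-angled Artin groups. The quotient of a right-angled Artin group by its center is again such a group. So the Main Theorem applies to the quotients of the third kind.

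Let $G$ be toral relatively hyperbolic. Its Grushko factors $G_i$ are one-ended and toral relatively hyperbolic, and each is abelian or centerless. By Guirardel--Levitt \cite{GL15}, a subgroup of finite index in $\Out(G_i)$ maps to a finite product of mapping class groups of compact surfaces and subgroups of groups $GL_n(\Z)$. The kernel is finitely generated abelian. Now apply Corollary~\ref{C:grushko}.
\end{proof}

For groups with torsion, we reduce to free products through the normalizers of finite edge groups. This method comes from \cite{Car,GL11}.

\begin{Thm}
If $G$ is a hyperbolic group, then $\Out(G)$ has FAD.
\end{Thm}

\begin{proof}
A subgroup of a hyperbolic group is virtually cyclic or has finite center. So such a subgroup and its quotient by its center both have FAD.

If $G$ is finite or two-ended, then $\Out(G)$ is finite. If $G$ is one-ended, then by \cite{Lev05,GL15} a subgroup of finite index in $\Out(G)$ maps, with finitely generated virtually abelian kernel, to a finite product of groups. Each of these is, up to finite index and finite kernel, a subgroup of the mapping class group of a surface. So $\Out(G)$ has FAD.

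Suppose $G$ has infinitely many ends. Let $c$ be the least order of a finite group over which $G$ splits. We argue by downward induction on $c$, which is possible because the orders of the finite subgroups of the original group are bounded. By accessibility \cite{Dun}, $G$ acts minimally on a simplicial tree $T$ with edge groups of order $c$, such that no vertex group splits over a group of order at most $c$. The vertex groups $G_v$ are hyperbolic, and each $\Out(G_v)$ has FAD by induction.

The vertex groups of order greater than $c$ are self-normalizing. They are also the maximal subgroups of order greater than $c$ that are elliptic in every such tree, so automorphisms permute them. Pass to the subgroup of finite index in $\Out(G)$ that preserves each of their conjugacy classes and each conjugacy class of finite subgroups. It remains to treat the kernel $K$ of the map from this subgroup to $\prod\Out(G_v)$.

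Let $C$ be an edge group and let $N_C$ be its normalizer, which is hyperbolic. The group $N_C/C$ acts on the fixed subtree of $C$ with trivial edge stabilizers and finite quotient. So it is a free product of a finitely generated free group and the finite family $\cF_C$ of its nontrivial vertex groups $(N_C\cap G_v)/C$.

Each element of $K$ has a representative that preserves $C$. Suppose this representative acts on a vertex group $G_v\supsetneq C$ as conjugation by $g$. Then $g$ normalizes $C$, so $g\in N_C$. We therefore get a homomorphism
\[
K\longrightarrow\prod_C\Out(N_C/C;\cF_C^{(t)}),
\]
where $C$ runs over representatives of the conjugacy classes of edge groups. The target has FAD by the Main Theorem.

Only finitely many automorphisms of the finitely generated group $N_C$ induce the identity on $N_C/C$. So the kernel of this homomorphism has a subgroup $K'$ of finite index whose image in every $\Out(N_C)$ is trivial.

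Consider the tree of cylinders $T_c$ of \cite{GL11}. Its vertices are the fixed subtrees of the edge groups, together with those vertices of $T$ that lie in at least two of these subtrees. Adjacency is inclusion. This tree is minimal and invariant under $\Aut(G)$. Its vertex groups have the form $N_C$ or $G_v$, and its edge groups have the form $G_e=N_C\cap G_v$. If $T_c$ is a point, then $K'$ is trivial. It cannot be a line, because the kernel of that action would be a normal subgroup elliptic in $T$, hence finite.

A subgroup of finite index in $K'$ acts trivially on $T_c/G$ and induces inner automorphisms of all vertex groups. By Levitt \cite[Sections 2 and 3]{Lev05}, it lies in the group generated by bitwists. A bitwist is given by elements $z\in G_v$ and $z'\in N_C$ that normalize $G_e$ and induce the same automorphism of it. Since $z'$ normalizes $C$, so does $z$. Hence $z\in G_e$, and the bitwist is a twist.

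By the same reference, the group of twists is the quotient of a finite product $\prod Z_j$ by a central subgroup. Here each $Z_j$ is the centralizer of an edge group in an adjacent vertex group. So the group of twists maps onto $\prod Z_j/Z(Z_j)$ with finitely generated abelian kernel. It has FAD by the first paragraph, and the theorem follows.
\end{proof}

\subsection{Weak coherence and assembly maps}

\begin{Thm}
Let $\Pi$ be a subgroup of one of the groups shown to have FAD in the Main Theorem or its Corollary. Then $\Pi$ has FDC and property A. If $\Pi$ has a finite classifying space, then it is weakly regular coherent, and the assembly map
\[
H_n\bigl(B\Pi;K^{-\infty}(R)\bigr)\longrightarrow K_n(R[\Pi])
\]
is split injective for every ring $R$ and every integer $n$.
\end{Thm}

\begin{proof}
The group $\Pi$ has FAD, and so it has the other properties in the hierarchy. Weak regular coherence follows from the Main Theorem of \cite{Gol}. Split injectivity for groups with FAD and a finite classifying space is proved in \cite{Bar,CG}.
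\end{proof}

This applies, for example, to subgroups of finite index with finite classifying spaces in $\Out(G)$. Such subgroups exist when $G$ is a right-angled Artin group \cite{DW} or a toral relatively hyperbolic group \cite{GL15}. For hyperbolic groups with torsion, the statement about property A confirms the expectation of \cite{BGH}.

\begin{thebibliography}{99}

\bibitem{Bar} A.~Bartels, \textit{Squeezing and higher algebraic K-theory}, K-Theory \textbf{28} (2003), 19--37.

\bibitem{BD} G.~Bell and A.~Dranishnikov, \textit{Asymptotic dimension}, Topology Appl. \textbf{155} (2008), 1265--1296.

\bibitem{BBF} M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \textit{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015), 1--64.

\bibitem{BFH} M.~Bestvina, M.~Feighn, and M.~Handel, \textit{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. \textbf{7} (1997), 215--244.

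\bibitem{BGH} M.~Bestvina, V.~Guirardel, and C.~Horbez, \textit{Boundary amenability of $\Out(F_N)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022). \texttt{arXiv:1705.07017}

\bibitem{Bon} C.~B\"onicke, \textit{On the dynamic asymptotic dimension of \'etale groupoids}. \texttt{arXiv:2307.07309}

\bibitem{Car} M.~Carette, \textit{The automorphism group of accessible groups}, J. London Math. Soc. \textbf{84} (2011), 731--748.

\bibitem{CG} G.~Carlsson and B.~Goldfarb, \textit{The integral K-theoretic Novikov conjecture for groups with finite asymptotic dimension}, Invent. Math. \textbf{157} (2004), 405--418.

\bibitem{DW} M.~Day and R.~Wade, \textit{Relative automorphism groups of right-angled Artin groups}, J. Topol. \textbf{12} (2019), 759--798.

\bibitem{DS} A.~Dranishnikov and J.~Smith, \textit{Asymptotic dimension of discrete groups}, Fund. Math. \textbf{189} (2006), 27--34.

\bibitem{Dun} M.~J.~Dunwoody, \textit{The accessibility of finitely presented groups}, Invent. Math. \textbf{81} (1985), 449--457.

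\bibitem{GaL} D.~Gaboriau and G.~Levitt, \textit{The rank of actions on $\R$-trees}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{28} (1995), 549--570.

\bibitem{Gol} B.~Goldfarb, \textit{Weak coherence and the K-theory of groups with finite decomposition complexity}, 2013. \texttt{arXiv:1307.5345}

\bibitem{GL11} V.~Guirardel and G.~Levitt, \textit{Trees of cylinders and canonical splittings}, Geom. Topol. \textbf{15} (2011), 977--1012.

\bibitem{GL15} V.~Guirardel and G.~Levitt, \textit{Splittings and automorphisms of relatively hyperbolic groups}, Groups Geom. Dyn. \textbf{9} (2015), 599--663.

\bibitem{Hor} C.~Horbez, \textit{The boundary of the outer space of a free product}, Israel J. Math. \textbf{221} (2017), 179--234.

\bibitem{Ji} L.~Ji, \textit{Asymptotic dimension and the integral K-theoretic Novikov conjecture for arithmetic groups}, J. Differential Geom. \textbf{68} (2004), 535--544.

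\bibitem{Kri} W.~Krieger, \textit{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 195--202.

\bibitem{Lev94} G.~Levitt, \textit{Graphs of actions on $\R$-trees}, Comment. Math. Helv. \textbf{69} (1994), 28--38.

\bibitem{Lev05} G.~Levitt, \textit{Automorphisms of hyperbolic groups and graphs of groups}, Geom. Dedicata \textbf{114} (2005), 49--70.

\bibitem{LL} G.~Levitt and M.~Lustig, \textit{Irreducible automorphisms of $F_n$ have north-south dynamics on compactified outer space}, J. Inst. Math. Jussieu \textbf{2} (2003), 59--72.

\bibitem{Mos} L.~Mosher, \textit{Hyperbolic extensions of groups}, J. Pure Appl. Algebra \textbf{110} (1996), 305--314.

\bibitem{Osi} D.~Osin, \textit{Asymptotic dimension of relatively hyperbolic groups}, Int. Math. Res. Not. (2005), 2143--2161.

\bibitem{Pil} S.~Pilgrim, \textit{On sharp bounds for the dynamic asymptotic dimension}. \texttt{arXiv:2301.12963}

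\bibitem{Wri} N.~Wright, \textit{Finite asymptotic dimension for CAT(0) cube complexes}, Geom. Topol. \textbf{16} (2012), 527--554.

\end{thebibliography}
\end{document}
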